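\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\g}{\widetilde{g}_4}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title{Quartic Gauss sums over primes with a sharp cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the sum of normalised quartic Gauss sums over the Gaussian primes of norm at most $X$, in any sector, is $O(X^{7/9+\eps})$. The earlier exponents are $19/20$ with a sharp cutoff (Patterson) and $5/6$ with a smooth one (David, Dunn, Hamieh and Lin). For the full disc and almost all $X$ we reach the conjectured exponent $3/4$. The main tools are a hybrid quadratic large sieve over $\mathbb{Q}(i)$ and a large sieve inequality for Fourier coefficients of quartic Eisenstein series with large spectral parameter.
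\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and statement of results}
Normalised Gauss sums of a fixed order $n\geq 3$ equidistribute on the unit circle as the modulus runs over primes. This was proved by Heath-Brown and Patterson \cite{HBP} for $n=3$ and by Patterson \cite{Pat87} in general. A finer question is the true size of their sum. In the cubic case Patterson \cite{Pat78} predicted the exponent $5/6$. Heath-Brown \cite{HB00} proved the corresponding upper bound, and Dunn and Radziwi\l\l\ \cite{DR} proved the asymptotic formula under the Generalised Riemann Hypothesis. An unconditional proof is given in the preprint \cite{OAIa}. This paper concerns $n=4$.

Let $\lambda=1+i$, $N(z)=|z|^2$ and $\psi(z)=\exp(2\pi i\Re z)$. A Gaussian integer $c$ is \emph{primary} if $c\equiv1 \pmod{\lambda^3}$. It then lies in one of the classes $\beta\in\{1,1+\lambda^3\}$ modulo $4$. For primary $c$ and $\nu\in\mathbb{Z}[i]$ put
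\[
\g(\nu,c):=\frac1{|c|}\sum_{d \bmod c}\leg{d}{c}_4\psi\Big(\frac{2\nu d}{c}\Big),
\qquad \g(c):=\g(1,c).
\]
For $\ell\in\mathbb{Z}$ and an arc $I\subseteq\mathbb{R}/2\pi\mathbb{Z}$ let
\[
\Sigma_\beta(X,\ell;I):=\sum_{\substack{c\equiv\beta \bmod 4\\ N(c)\leq X,\ \arg c\in I}}
\g(c)\Big(\frac{\overline c}{|c|}\Big)^{\ell}\Lambda(c),
\]
where $\Lambda$ is the von Mangoldt function of $\mathbb{Z}[i]$. We omit $I$ when it is the whole circle.

Patterson \cite{Pat87} bounded $\Sigma_\beta(X,\ell)$, for fixed $\ell$, with exponent $19/20$. David, Dunn, Hamieh and Lin \cite[Theorem 1.1]{DDHL} replaced the condition $N(c)\leq X$ by a fixed smooth weight and obtained the bound
\begin{equation}\label{old}
X^{5/6+\eps}+X^{3/4+\eps}|\ell|^{3/2+\eps}.
\end{equation}
They note that removing the weight by their method would cost a power of $X$. Smooth sums of the shifted Gauss sums $\g(\nu,c)$ were later estimated by David, Devin, Fazzari and Waxman \cite{DDFW}. It is conjectured in \cite[Conjecture 1.2]{DDHL} that $\Sigma_\beta(X,\ell)$ equals a constant multiple of $X^{3/4}$ up to $O(X^{1/2+\eps})$, the constant being non-zero exactly when $\ell\in\{0,1\}$.

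We remove the weight and lower the exponent at the same time.

\begin{theorem}\label{mainthm}
Let $\beta\in\{1,1+\lambda^3\}$ and $\eps>0$. Uniformly for $X\geq1$, $\ell\in\mathbb{Z}$ and arcs $I$, we have
\[
\Sigma_\beta(X,\ell;I)\ll_\eps X^{\eps}\Big(X^{7/9}+\min\big\{X^{3/4}|\ell|^{3/4},X^{5/6}\big\}+X^{1/2}|\ell|\Big).
\]
\end{theorem}

By partial summation this contains \eqref{old} for every $\ell$. The bound is $X^{7/9+\eps}$ for $|\ell|\leq X^{1/27}$, it is at most $X^{5/6+\eps}$ for $|\ell|\leq X^{1/3}$, and it saves a power for $|\ell|\leq X^{1/2-\delta}$. For \eqref{old} the last two ranges end at $X^{1/18}$ and $X^{1/6-\delta}$.

On average over the cutoff we obtain the conjectured exponent.

\begin{theorem}\label{meanthm}
Let $\beta\in\{1,1+\lambda^3\}$ and $\eps>0$. For $X\geq 1$ and $\ell\in\mathbb{Z}$ we have
\[
\Big(\frac1X\int_X^{2X}|\Sigma_\beta(x,\ell)|^4\,dx\Big)^{1/4}\ll_\eps X^{3/4+\eps}(1+|\ell|)^{3/4}.
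\]
\end{theorem}

In particular, for fixed $\ell$ we have $|\Sigma_\beta(x,\ell)|\leq x^{3/4+\eps}$ for all $x\in[X,2X]$ outside a set of measure $O(X^{1-\eps})$. Both theorems are unconditional. They fall short of the conjecture in two respects: we do not reach the exponent $3/4$ for every $X$, and we do not prove an asymptotic formula.

\subsection{Overall strategy of the paper}
In this sketch we take $\ell=0$ and the full disc, and we ignore congruences, common factors and powers $X^\eps$. Up to an error $X^{7/9}$, the sharp sum is controlled by averages over $|t|\asymp T$, with $T\leq X^{2/9}$, of smooth sums twisted by $N(c)^{-it}$. The identity $\Lambda=\mu*\log$ turns these into
\[
S(t)=\sum_{N(a)\asymp A}\ \sum_{N(b)\asymp B}\mu(a)\g(a)\g(b)\leg ab_2N(ab)^{-it},\qquad AB=X.
\]
Up to an angular character, $\mu(a)\g(a)$ is the conjugate of $\g(a)$; see \cite[Remark 1.3]{DDHL}. Hence either variable may serve as the smooth one, and we may assume $A\leq B$. Identities of this kind, which absorb $\mu$ into a Gauss sum, are central to the work on zero-free half-planes in \cite{OAIb} and, in the quartic case, in \cite{Ji}.

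We must show that $\mathcal{E}:=(XT)^{-1}\int_{|t|\asymp T}|S(t)|^2dt$ is $O(X^{5/9})$. The difficulty lies in the dependence on $T$. We prove that
\begin{align}
\mathcal{E}&\ll B/T+X^{1/2},\label{sk1}\\
\mathcal{E}&\ll AT^2+X^{1/2},\label{sk2}
\end{align}
and, for $T\geq X^{1/9}$ and $1\leq V\leq T$, that
\begin{align}
\mathcal{E}&\ll A^2+T^2,\label{sk3}\\
\mathcal{E}&\ll (A^2+AT^2)/V+T^2V^2.\label{sk4}
\end{align}

The Type-II bound \eqref{sk1} comes from a hybrid quadratic large sieve (Theorem \ref{hybrid}), in which the average over $t$ saves a full factor $T$ in the long variable. Hybrid mean values of this type go back to Jutila \cite{Jut}. Our proof combines the Hal\'asz--Montgomery method \cite{Mon} with a recursion modelled on that of Heath-Brown \cite{HB95}.

The Type-I bound \eqref{sk2} follows from the same sieve and the functional equation of Kubota's Dirichlet series. For bounded $T$ it amounts to the Lindel\"of-on-average estimate anticipated in \cite{DDHL}; compare \cite[Proposition 8.6]{DDFW}. Together, \eqref{sk1} and \eqref{sk2} give $\mathcal{E}\ll (XT)^{1/2}$. This proves Theorem \ref{meanthm}, and it settles the range $T\leq X^{1/9}$ of Theorem \ref{mainthm}.

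For larger $T$ we view the sum over $b$ as the Fourier coefficient at $a^2$ of an incomplete Eisenstein series. The bound \eqref{sk3} is an analogue of the classical mean square estimate \cite[Theorem 3.2]{Iwa}. We prove it by thickening a horosphere inside $\SL_2(\C)$, in the spirit of \cite{Ven}. For \eqref{sk4} we use the Hal\'asz--Montgomery method again, and treat the off-diagonal terms by a Rankin--Selberg summation formula. Rankin--Selberg convolutions of Kubota's series appear in \cite{Dia} and \cite{dFDH}, and related twisted large sieves for cusp forms are due to Luo \cite{Luo} and Qi \cite{Qi}. We need precise dependence on $T$, and so we derive the formula directly, by Poisson summation over triples of lattice vectors.

The bounds \eqref{sk1}, \eqref{sk2} and \eqref{sk4} meet at $A=X^{1/3}$, $T=V=X^{1/9}$. This is the source of the exponent $7/9$.

\section{Conventions}\label{convsec}
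We write $\OO=\mathbb{Z}[i]$. A star on a sum restricts it to primary squarefree elements, and divisors of primary elements are taken primary. The parameter $X$ is large, and all other lengths lie between $X^{-O(1)}$ and $X^{O(1)}$ unless we say otherwise. A quantity is \emph{negligible} if it is $O_J(X^{-J})$ for every $J$. The small number $\eps>0$ may change from line to line.

The Fourier transform on $\C$ is $\widehat f(\xi)=\int f(z)\psi(-z\xi)\,dz$, with Lebesgue measure. The lattice $\OO$ is then self-dual. The unitary characters of $\C^\times$ are
\[
\omega_{t,\ell}(z):=N(z)^{-it}(\overline z/|z|)^\ell\qquad(t\in\mathbb{R},\ \ell\in\mathbb{Z}),
\]
and we put $\|\omega_{t,\ell}\|:=|t|+|\ell|$. A \emph{progression of length $U$} is a set $\{\omega_0\theta^j:1\leq j\leq U\}$, where $\omega_0$ is any character and $\theta\in\{\omega_{1,0},\omega_{0,1}\}$.

A \emph{weight} is a member of a family of smooth functions on $(\C^\times)^n$ or $(0,\infty)^n$ that are supported in a common compact set and whose derivatives of each order are uniformly bounded. The letter $W$ always denotes a weight, not necessarily the same one. Implied constants may depend on the family and on $\eps$. To \emph{separate variables} is to write
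\begin{equation}\label{separate}
W(z_1,\dots,z_n)=\sum_k c_k(W)\,W_{k,1}(z_1)\cdots W_{k,n}(z_n),\qquad \sum_k\sup_W|c_k(W)|<\infty,
\end{equation}
with weights $W_{k,i}$ that do not depend on $W$. For this, expand $W$ in a Fourier series on a large box and multiply by a fixed cutoff. The coefficients have a rapidly decreasing majorant $b_k$, and one places a factor $b_k^{1/(2n)}$ in each $W_{k,i}$.

\begin{lemma}\label{phase}
Let $W(z,y)$ be a weight, where $y$ stands for any further variables. Let $Y>0$ and $u=\|\omega\|\geq1$. There is a weight $W_1$ such that
\begin{equation}\label{statphase}
\int_\C\omega(z)W\Big(\frac zY,y\Big)\psi(-z\xi)\,dz
=\frac{Y^2}{u}\,\overline\omega(\xi)W_1\Big(\frac{Y\xi}{u},y\Big)+O_J\big(Y^2(u+Y|\xi|)^{-J}\big),
\end{equation}
where the main term is zero for $\xi=0$. The error bound persists after differentiation in $y$. Moreover, if $u\geq X^\eps$ then
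\begin{equation}\label{latticesum}
\sum_{m\in\OO}\omega(m)W(m/Y)\ll\min\{Y^2,u\}.
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $Y=1$ in \eqref{statphase}. For $\omega=\omega_{t,\ell}$ the phase is $\Re(\rho\log z-2\pi z\xi)$, where $\rho=-2t+i\ell$ and $|\rho|\asymp u$. Unless $|\xi|\asymp u$, its gradient is $\gg u+|\xi|$ on the support of $W$, and we integrate by parts. If $|\xi|\asymp u$, the substitution $z\mapsto uz/\xi$ gives
\[
\omega(u)\overline\omega(\xi)N(u/\xi)\int_\C\exp\big(iu\Re(\rho u^{-1}\log z-2\pi z)\big)W(uz/\xi,y)\,dz.
\]
The phase no longer involves $\xi$ or $y$, and its only critical point $z=\rho/(2\pi u)$ is uniformly non-degenerate. By stationary phase in two real variables, the integral and each of its derivatives in $\xi/u$ and $y$ are $O(1/u)$. Inserting a smooth cutoff in $\xi/u$ proves \eqref{statphase}.

In \eqref{latticesum} the bound $Y^2$ is trivial. The bound $u$ follows from Poisson summation and \eqref{statphase}, since there are $O(u^2/Y^2)$ lattice points $\xi$ with $|\xi|\asymp u/Y$.
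\end{proof}

\section{Quartic Gauss sums}
We recall some facts from \cite[\S3]{DDHL}. For primary $a,b$, quartic reciprocity reads
\[
\leg ab_4=\iota(a,b)\leg ba_4,\qquad \iota(a,b):=(-1)^{(N(a)-1)(N(b)-1)/16}.
\]
The sign depends only on $a$ and $b$ modulo $4$, and the quadratic symbol $(\frac ab)_2=(\frac ab)_4^2$ is symmetric. With the supplementary laws it follows that, for $0\neq r\in\OO$ and primary $c$, the symbol $(\frac rc)_4$ depends only on $c$ modulo $16r$. For primary $a,b,c$ we have
\begin{gather}
\g(ab)=\iota(a,b)\leg ab_2\g(a)\g(b),\qquad |\g(c)|=\mu^2(c),\label{twisted}\\
\mu(c)\g(c)=\overline{\g(c)\,\omega_{0,1}(c)}.\label{mobius}
\end{gather}
The last identity is \cite[Remark 1.3]{DDHL}. It restates the evaluation $\g(c)^2=\mu(c)c/|c|$.

For a weight $W$ on $(0,\infty)$ put
\[
P_\beta(\nu,\omega;B):=\sum_{c\equiv\beta\bmod 4}\g(\nu,c)\omega(c)W(N(c)/B).
\]
The next lemma passes between $\g(a^2,b)$ and $\g(b)(\frac ab)_2$, which agree when $(a,b)=1$.

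\begin{lemma}\label{local}
Let $a$ be primary and squarefree.

\emph{(i)} Fix $\nu=\pm\lambda^{2j}$ with $j\geq0$. There are numbers $x(a,d)$ and $y(d,b)$ of modulus at most $1$ such that, for every finitely supported $f$,
\[
\sum_{c\ \mathrm{primary}}\g(\nu a^2,c)f(c)=\sum_{d\mid a}N(d)x(a,d)\sumstar_b y(d,b)\leg{a/d}{b}_2f(d^3b).
\]

\emph{(ii)} There are numbers $x_\beta(a,d)$ of modulus $1$ such that
\begin{multline*}
\sum_{b\equiv\beta\bmod4}\g(b)\leg ab_2\omega(b)W\Big(\frac{N(b)}B\Big)\\
=\sum_{d\mid a}\ \sum_{e\mid a^\infty}x_\beta(a,d)N(de)\,\omega(d^3e^4)\,
P_{d\beta}\Big(\frac{a^2}{d^2},\omega;\frac{B}{N(d^3e^4)}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
By \cite[(3.4)--(3.7)]{DDHL}, the sum $\g(\nu a^2,c)$ vanishes unless $c=d^3b$ with $d\mid a$ and $(a,b)=1$. In that case it equals
\[
\g(\nu a^2,d^3)\cdot\leg{d^3}{b}_4\leg{b}{d^3}_4\overline{\leg{\nu}{b}_4}\leg db_2\g(b)\cdot\leg{a/d}{b}_2,
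\]
and the first factor has modulus $N(d)$. This expression vanishes if $(a,b)\neq1$, so (i) follows. For (ii), take the second identity of \cite[Lemma 8.1]{DDHL} with $\nu=1$ and $\alpha=a$, at the point $s+1/2+it$, where $\omega=\omega_{t,\ell}$. Divide it by $\prod_{\pi\mid a}(1-\omega(\pi)^4N(\pi)^{1-4s})$ and apply Mellin inversion.
\end{proof}

\section{Dirichlet series and the Kubota multiplier}

\subsection{Dirichlet series}
Let $\zeta(s,\omega)=\sum_e\omega(e)N(e)^{-s}$, summed over primary $e$. For $\Re s>1$ put
\begin{equation}\label{Zdef}
Z_\beta(s,\nu,\omega):=\zeta(4s-1,\omega^4)\sum_{c\equiv\beta\bmod4}\frac{\g(\nu,c)\omega(c)}{N(c)^s}
=\sum_{c,e}\frac{N(e)\g(\nu,c)\omega(ce^4)}{N(ce^4)^s}.
\end{equation}
We need the following results of Kubota \cite{Kub}, Suzuki \cite{Suz} and Diaconu \cite{Dia}.

\begin{prop}\label{funceq}
Let $a$ be primary and squarefree, and let $\omega=\omega_{t,\ell}$. Then $Z_\beta(s,a^2,\omega)$ continues meromorphically to $\C$, with polynomial growth in vertical strips. It is entire if $\ell\neq0$. If $\ell=0$ it has at most a simple pole at $s=3/4-it$, with residue $O(N(a)^{-1/4})$. In the strip $-1/4\leq\Re s\leq1/2-\eps$ we have
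\[
Z_\beta(s,a^2,\omega)=\sum_{\beta',\nu}\gamma_{\beta,\beta',\nu}(s,a,\omega)Z_{\beta'}(1-s,\nu a^2,\overline\omega).
\]
Here $\beta'\in\{1,1+\lambda^3\}$, and $\nu$ runs over a fixed finite set of numbers $\pm\lambda^{2j}$. The coefficients are holomorphic in the strip and satisfy
\[
\gamma_{\beta,\beta',\nu}(s,a,\omega)\ll\big(N(a)(1+|s|+\|\omega\|)^3\big)^{1-2\Re s}.
\]
\end{prop}

\begin{proof}
Up to a constant, $Z_\beta(s,\nu,\omega)$ is one of the functions $Z_{i1}(s+1/2+it,\nu,\ell)$ of \cite[\S4]{DDHL}. The continuation and the pole are given there in Proposition 4.3 and Remark 4.4, and the bound for the residue is Corollary 4.5. The functional equation is \cite[(4.28)]{DDHL}, with its right side expanded by \cite[Remark 4.2]{DDHL}. Each coefficient is the product of $N(a)^{1-2s}$, three quotients of gamma functions, and a factor that is bounded in the strip. Stirling's formula gives the stated bound, as in the proof of \cite[Lemma 9.4]{DDHL}.
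\end{proof}

\subsection{The multiplier}
Matrices act on row vectors from the right, and $n(z):=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$. Let $\Gamma$ be the principal congruence subgroup of level $16$ in $\SL_2(\OO)$. Kubota's character $\kappa:\Gamma\to\{\pm1,\pm i\}$ satisfies $\kappa\left(\begin{smallmatrix}p&q\\r&s\end{smallmatrix}\right)=(\frac rp)_4$ for $r\neq0$; see \cite[\S4.3]{DDHL}. Fix $\beta$, and define a function on $\OO^2$ by
\[
\chi(c,d):=\leg dc_4\quad\text{if } c\equiv\beta \ (\mathrm{mod}\ 4)\text{ and }16\mid d,\qquad \chi(c,d):=0\quad\text{otherwise}.
\]
It is supported on primitive vectors. The following transformation law is standard, but we include a proof that covers both classes $\beta$.

\begin{lemma}\label{kubota}
We have $\chi(v\gamma)=\overline{\kappa(\gamma)}\chi(v)$ for all $v\in\OO^2$ and $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
The support of $\chi$ is stable under $\Gamma$, so let $v=(c,d)$ lie in it. Write $\gamma=\left(\begin{smallmatrix}p&q\\r&s\end{smallmatrix}\right)$ and $v\gamma=(c',d')$. Then $c'=cp+dr$ and $c=sc'-rd'$. Suppose first that $r\neq0$ and $(r,c)=1$. Then $c'$ is coprime to $cr$, and $\iota(c,c')=(\frac{-1}{c'})_4$ because $c\equiv c'\pmod 4$. Hence
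\[
\leg{-rd'}{c'}_4=\leg{c}{c'}_4=\leg{-1}{c'}_4\leg{c'}{c}_4=\leg{-1}{c'}_4\leg{dr}{c}_4.
\]
Since $c'\equiv cp\pmod{16r}$, we have $(\frac r{c'})_4=(\frac rc)_4(\frac rp)_4$, and the claim follows.

In general, use $(r,s)=1$ to choose $x\in16\OO$ such that $x(r-sx)$ is non-zero and coprime to $cc'$. The case just treated applies in turn to the two factors of
$\gamma=\left(\begin{smallmatrix}p-qx&q\\r-sx&s\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$.
\end{proof}

Let $\sigma$ run over a fixed set of representatives of $\SL_2(\OO)/\Gamma$ that contains the identity, and put $\chi_\sigma(v):=\chi(v\sigma)$. As $\Gamma$ is normal, $\chi_\sigma$ also transforms under $\Gamma$ by a character of order dividing $4$. It is therefore invariant under $n(64\OO)$. For $h\in\OO$ and $c\neq0$ we may define
\[
G_\sigma(h,c):=\frac1{|c|}\sum_{d\bmod 64c}\chi_\sigma(c,d)\psi\Big(\frac{hd}{64c}\Big).
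\]
Writing $d=16d'$, we find that
\begin{equation}\label{Gtog}
G_{\mathrm{id}}(8\nu,c)=16\,\g(\nu,c)\ \text{ if } c\equiv\beta\ (\mathrm{mod}\ 4),\qquad G_{\mathrm{id}}(8\nu,c)=0\ \text{ otherwise}.
\end{equation}

\section{A hybrid quadratic large sieve over $\mathbb{Q}(i)$}
We start from Heath-Brown's quadratic large sieve \cite{HB95}, as extended to $\mathbb{Q}(i)$ by Onodera.

\begin{theorem}[{\cite[Theorem 1]{On}; see also \cite{GL}}]\label{quadsieve}
For $M,L\geq1$ and complex numbers $x_n$,
\[
\sumstar_{N(m)\leq M}\Big|\sumstar_{N(n)\leq L}x_n\leg nm_2\Big|^2\ll(ML)^\eps(M+L)\sum_n|x_n|^2.
\]
\end{theorem}

\begin{theorem}\label{hybrid}
Let $\Omega$ be a progression of length $U$. For $M,L\geq1$ and complex numbers $x_n$,
\[
\sum_{\omega\in\Omega}\ \sumstar_{N(m)\leq M}\Big|\sumstar_{N(n)\leq L}x_n\omega(n)\leg nm_2\Big|^2\ll(MLU)^\eps(L+MU^2)\sum_n|x_n|^2.
\]
\end{theorem}

\begin{proof}
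Let $\mathcal{B}(M,L,U)$ be the best constant in front of $\sum|x_n|^2$, over all progressions of length at most $U$. Fix $\delta>0$ and put $D=X^\delta$. We prove by induction on $k\geq0$ that, for every $\eps>0$,
\begin{equation}\label{induct}
\mathcal{B}(M,L,U)\ll_{k,\delta,\eps}X^\eps(L+DMU^2)\qquad\big(M,L,U\leq X,\quad M\leq D^{(k-1)/2}\big).
\end{equation}
The theorem follows on taking $X=MLU$, $\delta$ small and $k\geq 1+2/\delta$. For $k=0$ the sum over $m$ is empty.

Let $k\geq1$. At the cost of $X^\eps$ we restrict to dyadic ranges $N(m)\asymp M$ and $N(n)\asymp L$. It is enough to prove the bound $X^\eps L$ under the assumption
\begin{equation}\label{long}
L\geq DMU^2.
\end{equation}
Indeed, if $DM\leq L<DMU^2$, we cut $\Omega$ into progressions of length at most $(L/DM)^{1/2}$ and obtain $X^\eps U(DML)^{1/2}\leq X^\eps DMU^2$. If $L<DM$, then Theorem \ref{quadsieve} suffices.

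By duality we must show that
\[
\sumstar_{N(n)\asymp L}\Big|\sum_{j\leq U}\theta(n)^jY_j(n)\Big|^2\ll X^\eps L\|y\|^2,
\qquad Y_j(n):=\sumstar_{N(m)\asymp M}y_{j,m}\leg nm_2,
\]
where $\|y\|$ is the $\ell^2$ norm. We write $y_j=(y_{j,m})_m$, and a subscript $f$ on a norm restricts it to $f\mid m$. By the Cauchy--Schwarz inequality and the divisor bound,
\begin{equation}\label{divisor}
\sum_fN(f)^{-1/2}\|y\|_f\ll X^\eps\|y\|,
\end{equation}
and the same holds for any subsequence of $y$.

Every non-zero $n\in\OO$ can be written as $n=\nu n_1n_2^2$, with $\nu\in\{1,i,\lambda,i\lambda\}$ and $n_1$ primary and squarefree. This is unique up to the sign of $n_2$. Let $w\geq0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a suitable weight $W\geq0$, our sum is at most $\sum_{j_1,j_2}\mathcal{Q}(j_1,j_2)$, where
\[
\mathcal{Q}(j_1,j_2):=\sum_{n\in\OO}W\Big(\frac n{\sqrt L}\Big)w\Big(\frac{N(n_2)}U\Big)\eta(n)Y_{j_1}(n)\overline{Y_{j_2}(n)},\qquad\eta:=\theta^{j_1-j_2}.
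\]
By Theorem \ref{quadsieve}, the pairs with $|j_1-j_2|\leq X^\eps$ contribute
\[
\ll X^\eps\sum_{0<N(n_2)\leq2U}\Big(\frac L{N(n_2)^2}+M\Big)\|y\|^2\ll X^\eps L\|y\|^2.
\]
For the other pairs write $\mathcal{Q}=\mathcal{Q}'-\mathcal{Q}''$, where $w$ is replaced by $1$ in $\mathcal{Q}'$ and by $1-w$ in $\mathcal{Q}''$.

\smallskip
\emph{The sum $\mathcal{Q}''$.} Fix $\nu$, localise smoothly to $N(n_2)\asymp E\gg U$, and separate $n_1$ from $n_2$. Open $Y_{j_1}$ and $Y_{j_2}$, with variables $m_1$ and $m_2$, and use
\[
\leg{n_2^2}{m_i}_2=\sum_{f_i\mid m_i,\ f_i\mid n_2}\mu(f_i).
\]
Fix $f_1,f_2$, and let $F$ be the norm of their least common multiple. By \eqref{latticesum}, the sum over $n_2$ is $\ll\min\{E/F,U\}$. By the Cauchy--Schwarz inequality and Theorem \ref{quadsieve}, the sum over $n_1,m_1,m_2$ is
\[
\ll X^\eps\prod_{i=1,2}\Big(\frac M{N(f_i)}+\frac L{E^2}\Big)^{1/2}\|y_{j_i}\|_{f_i}.
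\]
From $E\gg U$ and \eqref{long} we get
\[
\min\Big\{\frac EF,U\Big\}\Big(\frac M{N(f_i)}+\frac L{E^2}\Big)\ll\frac{MU+L/U}{N(f_i)}\ll\frac{L}{UN(f_i)}.
\]
Hence $\mathcal{Q}''(j_1,j_2)\ll X^\eps LU^{-1}\|y_{j_1}\|\|y_{j_2}\|$ by \eqref{divisor}. The sum over $j_1,j_2$ is $\ll X^\eps L\|y\|^2$.

\smallskip
\emph{The sum $\mathcal{Q}'$.} Restrict to $|j_1-j_2|\asymp u$, where $X^\eps\leq u\leq U$. Write $m_i=dq_i$ with $(q_1,q_2)=1$, so that $N(q_i)\asymp Q:=M/N(d)$. Detect $(n,d)=1$ by $\sum_{e\mid d,\,e\mid n}\mu(e)$. With $\phi(z)=\eta(z)W(z/\sqrt L)$, Poisson summation gives
\[
\sum_{e\mid n}\leg n{q_1q_2}_2\phi(n)=\frac{\tau(q_1)\tau(q_2)}{N(eq_1q_2)}\sum_{h\in\OO}\leg{eh}{q_1q_2}_2\widehat\phi\Big(\frac h{eq_1q_2}\Big).
\]
Here $\tau(q)=\sum_{x\bmod q}(\frac xq)_2\psi(x/q)$ has modulus $|q|$, and it is multiplicative by quadratic reciprocity. By Lemma \ref{phase} we may, with negligible error, replace the value of $\widehat\phi$ by $Lu^{-1}\eta(eq_1q_2/h)$ times a weight. On its support $h\neq0$, and by \eqref{long},
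\[
N(h)\asymp u^2N(e)Q^2/L\leq Q/D.
\]

Write $h=\nu h_1h_2^2$ as before, localise to $N(h_2)\asymp E$, and separate $h_1,h_2,q_1,q_2$. Then $N(h_1)\ll K:=Q/(DE^2)$. Detect $(h_2,q_i)=1$ by a M\"obius sum over $f_i\mid(h_2,q_i)$. The $f_i$ are coprime, and $F:=N(f_1f_2)\ll E$. By \eqref{latticesum}, the sum over $h_2$ is $\ll V:=\min\{E/F,u\}$. Finally, detect $(q_1,q_2)=1$ by a M\"obius sum over $r\mid(q_1,q_2)$. For fixed $d,e,\nu,E,f_1,f_2,r$ we are left with
\begin{equation}\label{dualform}
\frac{LV}{Qu}\sum_{|j_1-j_2|\asymp u}\ \sumstar_{N(h_1)\ll K}\ \prod_{i=1,2}
\Big|\sumstar_{\substack{N(q)\asymp Q\\ [f_i,r]\mid q}}y^{(i)}_{j_i,q}\,\eta(q)\leg q{h_1}_2\Big|.
\end{equation}
Here $y^{(i)}_{j_i,q}\ll|y_{j_i,dq}|$, and this coefficient depends neither on $h_1$ nor on $j_{3-i}$.

For fixed $j_i$, the character $\eta$ runs through $O(u/V)$ progressions of length at most $\max\{V,1\}$. Since $K\leq M/D$, the induction hypothesis applies to each of them, with $q/f_i$ as the inner variable. Also $DKV^2\leq Q/F^2$. So the sum over $j_1,j_2,h_1$ of the square of the $i$th factor is
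\[
\ll X^\eps\frac uV\Big(\frac Q{N(f_i)}+DKV^2\Big)\|y\|^2_{d[f_i,r]}\ll X^\eps\frac{uQ}{VN(f_i)}\|y\|^2_{d[f_i,r]}.
\]
Therefore \eqref{dualform} is $\ll X^\eps L\prod_iN(f_i)^{-1/2}\|y\|_{d[f_i,r]}$. By \eqref{divisor}, the sum over $f_1,f_2$ is $\ll X^\eps L\|y\|_{dr}^2$. Summing over $d$, $r$ and $e\mid d$ with the divisor bound gives $X^\eps L\|y\|^2$. This completes the induction.
\end{proof}

\section{Preliminary reductions}
Fix a smooth compactly supported function $R$ on $(0,\infty)$ that equals $1$ on $[1/4,4]$, and put
\[
H(\omega):=\sum_{c\equiv\beta\bmod4}\g(c)\omega(c)\Lambda(c)R\Big(\frac{N(c)}X\Big).
\]
We reduce $H(\omega)$ to bilinear sums
\begin{equation}\label{Sdef}
S(\omega):=\sumstar_{N(a)\leq A}\alpha_a\omega(a)\sum_{b\equiv\beta'\bmod4}\g(b)\leg ab_2\omega(b)W\Big(\frac{N(b)}B\Big),
\end{equation}
where $\beta'\in\{1,1+\lambda^3\}$, the numbers $\alpha_a$ and the weight $W$ do not depend on $\omega$, and
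\begin{equation}\label{ranges}
|\alpha_a|\leq1,\qquad 1\leq A\ll B,\qquad AB\asymp X.
\end{equation}

\begin{lemma}\label{reduce}
Let $\Omega$ be a progression, and let $\Omega'$ be the progression $\{\omega_{0,1}\overline\omega:\omega\in\Omega\}$. Then
\[
\sum_{\omega\in\Omega}|H(\omega)|^2\ll X^\eps\sup_S\Big(\sum_{\omega\in\Omega}|S(\omega)|^2+\sum_{\omega\in\Omega'}|S(\omega)|^2\Big),
\]
where $S$ runs over sums \eqref{Sdef} that satisfy \eqref{ranges}.
\end{lemma}

\begin{proof}
Insert $\Lambda(c)=\sum_{ab=c}\mu(a)\log N(b)$ and use \eqref{twisted}. Fix the classes of $a$ and $b$ modulo $4$, make smooth dyadic partitions, and separate variables. This writes $H(\omega)$ as a linear combination, with coefficients independent of $\omega$ and of total size $O(X^\eps)$, of sums
\[
\sum_{a\equiv\beta_1\bmod 4}\ \sum_{b\equiv\beta_2\bmod 4}\mu(a)\g(a)\g(b)\leg ab_2\omega(ab)W_1\Big(\frac{N(a)}A\Big)W_2\Big(\frac{N(b)}B\Big)
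\]
with $AB\asymp X$. If $A\leq B$, this has the required form. If $A>B$, we take the complex conjugate. By \eqref{mobius},
\[
\overline{\mu(a)\g(a)\g(b)\omega(ab)}=\mu(b)\g(b)\g(a)\,(\omega_{0,1}\overline\omega)(ab),
\]
and it remains to exchange the names of $a$ and $b$.
\end{proof}

\section{Type-II estimates}

\begin{prop}\label{type2}
Let $\Omega$ be a progression of length $U$, and let $S$ be as in \eqref{Sdef} and \eqref{ranges}. Then
\[
\sum_{\omega\in\Omega}|S(\omega)|^2\ll X^{1+\eps}(B+UX^{1/2}).
\]
\end{prop}

\begin{proof}
Cut $\Omega$ into $O(1+U\sqrt{A/B})$ progressions of length $O(\sqrt{B/A})$. On each of them, the Cauchy--Schwarz inequality in $a$ and Theorem \ref{hybrid} give the bound $X^\eps AB^2$.
\end{proof}

\section{Large sieve inequalities for metaplectic Fourier coefficients}
Throughout this section $X^{1/9}\leq T\leq X$. For a weight $W$ on $\C^\times$ put
\[
\mathcal{F}_\sigma(h,\omega;C):=\sum_{0\neq c\in\OO}G_\sigma(h,c)\omega(c)W(c/C).
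\]
By \eqref{Gtog}, with matching weights,
\begin{equation}\label{FtoP}
\mathcal{F}_{\mathrm{id}}(8a^2,\omega;\sqrt B)=16P_\beta(a^2,\omega;B).
\end{equation}
Let $[v_1,v_2]$ be the determinant of the matrix with rows $v_1,v_2$. For $k\neq0$, the group $\SL_2(\OO)$ acts freely on the pairs in $\OO^2$ with $[v_1,v_2]=k$. By Hermite's normal form there are $O(N(k)^2)$ orbits.

\subsection{The mean square}

\begin{prop}\label{parseval}
If $\|\omega\|\asymp T$, then
\[
\sum_{|h|\leq A}|\mathcal{F}_\sigma(h,\omega;C)|^2\ll C^2(A^2+T^2).
\]
\end{prop}

\begin{proof}
We may assume $A\geq T$. Put $D=C/A$. A \emph{test function} will mean a function $\phi(c,d)=\omega(c)W(c/C,d/D)$, where $W$ satisfies the conditions for a weight on $\C^\times\times\C$. For $g\in G:=\SL_2(\C)$ form the incomplete Eisenstein series
\[
F_\phi(g):=\sum_{v\in\OO^2}\chi_\sigma(v)\phi(vg).
\]
By Lemma \ref{kubota}, $|F_\phi|$ is a function on $\Gamma\backslash G$.

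\smallskip
\emph{Step 1: the global norm.} We claim that
\begin{equation}\label{global}
\int_{\Gamma\backslash G}|F_\phi(g)|^2\,dg\ll C^2D^2.
\end{equation}
Expand the square as a sum over primitive $v_1,v_2$, and let $k=[v_1,v_2]$. If $k=0$, then $v_2$ is a unit multiple of $v_1$. By unfolding, these pairs contribute $\ll\int_{\C^2}|\phi|^2\ll C^2D^2$.

Otherwise $0<|k|\ll CD$, so the pairs form $X^{O(1)}$ orbits under $\Gamma$. The product $\chi_\sigma(v_1)\overline{\chi_\sigma(v_2)}$ is constant on each orbit. Hence an orbit unfolds to a bounded multiple of
\[
\int_G\phi(v_1g)\overline{\phi(v_2g)}\,dg=\frac1{N(k)}\iiint\phi(c_1,d_1)\,\overline\phi\Big(c_2,\frac{k+c_2d_1}{c_1}\Big)\frac{dc_1\,dd_1\,dc_2}{N(c_1)}.
\]
Since $d_1/c_1\ll D/C$, the second factor is $\overline\omega(c_2)$ times a weight in $c_2/C$. The integral over $c_2$ is negligible by \eqref{statphase} with $\xi=0$. This proves \eqref{global}.

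\smallskip
\emph{Step 2: restriction to a horosphere.} Let $\mathcal{D}$ be a fundamental square for $\C/64\OO$. We claim that
\begin{equation}\label{horo}
\int_{\mathcal{D}}|F_\phi(n(z))|^2\,dz\ll C^2D^2.
\end{equation}
For a small constant $\delta>0$ let
\[
\mathcal{P}=\Big\{p=\begin{pmatrix}1/y&0\\x&y\end{pmatrix}:|y-1|\leq\delta,\ |x|\leq\delta A/T\Big\}.
\]
In the coordinates $g=n(z)p$, Haar measure is $dz\,dx\,dy$, and $\mathcal{P}$ has measure $\asymp A^2/T^2$. Put $\phi_p(c,d):=\phi((c,d)p^{-1})=\phi(cy-dx,d/y)$. On its support $|d|\,|x|\ll\delta C/T$, and
\[
\omega(cy-dx)=\omega(y)\omega(c)\,\omega\Big(1-\frac{dx}{cy}\Big).
\]
The last factor has bounded derivatives in $c/C$ and $d/D$. So the $\phi_p$ are test functions, uniformly in $p$. As in \eqref{separate}, we can write $\phi_p=\sum_kc_k(p)\phi_k$, with test functions $\phi_k$ independent of $p$ and with $|c_k(p)|\leq b_k$, $\sum b_k\ll1$. Now $F_\phi(n(z))=F_{\phi_p}(n(z)p)$. Averaging over $p$, we get
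\begin{equation}\label{thick}
\int_{\mathcal{D}}|F_\phi(n(z))|^2\,dz\ll\frac{T^2}{A^2}\sum_kb_k\int_{n(\mathcal{D})\mathcal{P}}|F_{\phi_k}(g)|^2\,dg.
\end{equation}

Fix $g\in G$, and suppose that $\gamma g\in n(\mathcal{D})\mathcal{P}$ with $\gamma\in\Gamma$. The bottom row of $\gamma g$ determines $\gamma$ up to $O(1)$ choices. It is a primitive vector of the unimodular lattice $\OO^2g$, and it lies in the convex body $\{(x,y):|x|\leq A/T,\ |y|\leq2\}$. If all such vectors are parallel, there are at most four. Otherwise the body, which is stable under multiplication by $i$, contains four lattice vectors independent over $\mathbb{R}$. The number of lattice points in it is then bounded by a constant times its volume. In both cases there are $O(A^2/T^2)$ elements $\gamma$. Hence \eqref{horo} follows from \eqref{global} and \eqref{thick}.

\smallskip
\emph{Step 3: Parseval's identity.} Let $w\geq0$ be smooth, non-zero and supported in the unit disc. Then $|\widehat w(\xi)|\gg1$ for $|\xi|\leq1/64$. Take the test function
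\[
\phi(c,d)=\omega(c)W(c/C)\frac C{|c|}\,w(Ad/c).
\]
Poisson summation in $d$ modulo $64c$ gives
\[
F_\phi(n(z))=\frac C{(64A)^2}\sum_{h\in\OO}\widehat w\Big(\frac h{64A}\Big)\mathcal{F}_\sigma(h,\omega;C)\psi\Big(\frac{hz}{64}\Big).
\]
By \eqref{horo}, the sum in the proposition is $\ll A^4C^{-2}\cdot C^2D^2=A^2C^2$.
\end{proof}

\subsection{A Rankin--Selberg summation formula}
For a function $\Psi$ of three complex variables put
\[
\mathcal{R}(\Psi):=\sum_\sigma\sum_{m\neq0}N(m)\sum_{c_1,c_2\neq0}\ \sum_hG_\sigma(h,c_1)\overline{G_\sigma(h,c_2)}\,\Psi(mc_1,mc_2,m^2h),
\]
where $m,c_1,c_2,h$ run over $\OO$. By Lemma \ref{kubota}, the bounded kernel
$\mathcal{X}(v_1,v_2):=\sum_\sigma\chi_\sigma(v_1)\overline{\chi_\sigma(v_2)}$
is invariant under $\SL_2(\OO)$. So we may also define
\[
\mathcal{G}(\Phi):=\sum_{(v_0,v_1,v_2)}\mathcal{X}(v_1,v_2)\,\Phi\big([v_1,v_0],[v_2,v_0],[v_1,v_2]\big),
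\]
summed over the $\SL_2(\OO)$-orbits of triples in $\OO^2$ that span $\C^2$. The number of orbits with three given determinants grows at most polynomially in these determinants.

\begin{lemma}\label{RS}
\emph{(i)} Let $\Psi(c_1,c_2,h)$ be a Schwartz function whose support in $(c_1,c_2)$ is a compact subset of $(\C^\times)^2$. Let $\widehat\Psi$ be its Fourier transform in $h$. Then $\mathcal{R}(\Psi)=4\cdot64^2\,\mathcal{G}(\Phi)$, where
\begin{equation}\label{PsiPhi}
\Phi(c_1,c_2,k)=\frac1{|c_1c_2|}\widehat\Psi\Big(c_1,c_2,\frac k{64c_1c_2}\Big).
\end{equation}

\emph{(ii)} If $\Phi$ is smooth and compactly supported in $(\C^\times)^3$, then $\mathcal{G}(\Phi)=\mathcal{G}(\Phi^*)$, where
\[
\Phi^*(c_1,c_2,k):=\frac1{N(k)}\iint\Phi(z_1,z_2,k)\,\psi\Big(\frac{z_1c_2-z_2c_1}k\Big)dz_1\,dz_2.
\]
\end{lemma}

\begin{proof}
For (i), open the two Gauss sums and apply Poisson summation in $h$. The dual variable combines with $d_2$ modulo $64c_2$ to give a sum over all $d_2\in\OO$. With $v_i=(c_i,d_i)$, the terms with given $\sigma,m,c_1,c_2$ become
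\[
\frac{1}{N(m)|c_1c_2|}\sum_{d_1\bmod64c_1}\ \sum_{d_2\in\OO}\chi_\sigma(v_1)\overline{\chi_\sigma(v_2)}\,
\widehat\Psi\Big(mc_1,mc_2,\frac{[v_1,v_2]}{64m^2c_1c_2}\Big).
\]
Put $v_0=(0,m)$, so that $[v_i,v_0]=mc_i$. After summing over $\sigma$ we obtain the summand of $\mathcal{G}(\Phi)$, with $(v_1,v_2)$ taken modulo $n(64\OO)$. Every non-zero vector is equivalent to $(0,m)$ for exactly four values of $m$, and the stabiliser of $(0,m)$ is $n(\OO)$. So each orbit is counted $4\cdot64^2$ times.

For (ii), fix the orbit of $(v_1,v_2)$, with $k=[v_1,v_2]\neq0$. Then $v_0$ runs over all of $\OO^2$. Apply Poisson summation for the self-dual pairing $\psi([v,v_0])$. In the coordinates $z_i=[v_i,v]$ and $c_i=[v_i,v_0]$, we have $dv=N(k)^{-1}dz_1\,dz_2$ and $[v,v_0]=(z_1c_2-z_2c_1)/k$. This gives the claim.
\end{proof}

\begin{lemma}\label{RSbound}
Let $\|\omega_1\|\asymp\|\omega_2\|\asymp T$, let $\eta$ be a character, and let
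\[
\Psi(c_1,c_2,h)=\omega_1(c_1)\overline{\omega_2}(c_2)\eta(h)W\Big(\frac{c_1}C,\frac{c_2}C,\frac hA\Big).
\]
\begin{enumerate}
\item[(i)] We have $\mathcal{R}(\Psi)\ll X^\eps C^2(A^2+AT^2)$.
\item[(ii)] If $u:=\|\omega_1\overline{\omega_2}\eta^2\|\geq X^\eps$, then $\mathcal{R}(\Psi)\ll X^\eps C^2(A^2+uT^2)$.
\item[(iii)] Suppose that $\omega_1\overline{\omega_2}=\eta^2$ and that $u:=\|\eta\|$ satisfies $X^\eps\leq u\leq\frac12\min_i\|\omega_i\|$. Then
\[
\mathcal{R}(\Psi)\ll X^\eps C^2\big(A^2/u+u^2T^2\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Localise smoothly to $N(m)\asymp E$. Then $|c_i|\asymp C/\sqrt E$ and $|h|\asymp A/E$, so $1\ll E\ll A$. Separate the four variables. By the Cauchy--Schwarz inequality and Proposition \ref{parseval}, the sum over $c_1,c_2,h$ is $\ll C^2E^{-1}(A^2E^{-2}+T^2)$. The sum over $m$, including the factor $N(m)$, is trivially $\ll E^2$. This gives (i). The character in the sum over $m$ is $\omega_1\overline{\omega_2}\eta^2$. In case (ii) this sum is therefore $\ll E\min\{E,u\}$ by \eqref{latticesum}, which gives (ii).

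For (iii) we make three transformations and evaluate each by Lemma \ref{phase}. In each step the error is $O_J(X^{-J}(1+|x|)^{-J})$ at the point $x\in\C^3$, for every $J$. It makes a negligible contribution to $\mathcal{R}$ or $\mathcal{G}$, and we discard it before the next step. We write $\approx$ for equality up to such an error. Put
\[
K=\frac{uC^2}A,\qquad C_1=\frac{KT}C=\frac{uTC}A,\qquad A_1=\frac{uC_1^2}K=\frac{u^2T^2}A.
\]
First, the function \eqref{PsiPhi} is
\[
\Phi\approx\frac{A^2}{uC^2}\,(\omega_1\eta)(c_1)\,(\overline{\omega_2}\eta)(c_2)\,\overline\eta(k)\,W\Big(\frac{c_1}C,\frac{c_2}C,\frac kK\Big).
\]
Second, $\|\omega_1\eta\|\asymp\|\overline{\omega_2}\eta\|\asymp T$, so each integral in $\Phi^*$ contributes a factor $C^2/T$. The resulting character in $k$ is $\omega_1\overline{\omega_2}\eta=\eta^3$, and
\[
\Phi^*\approx\frac{A^2}{uC_1^2}\,(\omega_2\overline\eta)(c_1)\,(\overline{\omega_1\eta})(c_2)\,\eta^3(k)\,W\Big(\frac{c_1}{C_1},\frac{c_2}{C_1},\frac kK\Big).
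\]
Third, let $\Psi^*$ be the function that corresponds to the right side under \eqref{PsiPhi}. Since $\omega_2\eta^2=\omega_1$,
\[
\widehat{\Psi^*}(c_1,c_2,\xi)=\frac{A^2}u\,\omega_1(c_1)\overline{\omega_2}(c_2)\eta^3(\xi)\,W\Big(\frac{c_1}{C_1},\frac{c_2}{C_1},\frac{A_1\xi}u\Big),
\]
and Fourier inversion gives
\[
\Psi^*\approx\frac{A^2}{A_1^2}\,\omega_1(c_1)\overline{\omega_2}(c_2)\overline\eta^3(h)\,W\Big(\frac{c_1}{C_1},\frac{c_2}{C_1},\frac h{A_1}\Big).
\]
By Lemma \ref{RS}, the difference $\mathcal{R}(\Psi)-\mathcal{R}(\Psi^*)$ is negligible. Part (ii) applies to the last expression, because $\omega_1\overline{\omega_2}\,\overline\eta^6=\overline\eta^4$. We obtain
\[
\mathcal{R}(\Psi)\ll X^\eps\frac{A^2C_1^2}{A_1^2}(A_1^2+uT^2)=X^\eps C^2\Big(u^2T^2+\frac{A^2}u\Big).\qedhere
\]
\end{proof}

\subsection{The large sieve}

\begin{prop}\label{spectral}
Let $\Omega$ be a progression of length $V$ with $\|\omega\|\asymp T$ for all $\omega\in\Omega$. For $A\geq1$ and complex numbers $y_a$,
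\[
\sum_{\omega\in\Omega}\Big|\sumstar_{N(a)\leq A}y_a\omega(a)P_\beta(a^2,\omega;B)\Big|^2\ll X^\eps B\big(A^2+AT^2+T^2V^3\big)\sum_a|y_a|^2.
\]
\end{prop}

\begin{proof}
We may restrict to $N(a)\asymp A$. We have $V\ll T$. After cutting $\Omega$ into $O(1)$ pieces and splitting by parity, we may assume that the characters are $\omega_j=\omega_0\theta^{2j}$, where $j$ runs over an interval of length at most $\min\{V,\frac12\min_j\|\omega_j\|\}$. Note that
\[
\omega_j(a)=\omega_0(a)\,\theta(8)^{-j}\,\theta(8a^2)^j.
\]
Put $C=\sqrt B$. By \eqref{FtoP} and duality, it suffices to bound
\[
\sumstar_{N(a)\asymp A}\Big|\sum_jx_j\theta(8a^2)^j\mathcal{F}_{\mathrm{id}}(8a^2,\omega_j;C)\Big|^2
\qquad\text{when }\sum_j|x_j|^2=1.
\]
The numbers $8a^2$ are distinct and have modulus $\asymp A$. By positivity, for a suitable weight $W_0\geq0$, this sum is at most
\[
\sum_\sigma\sum_{m\neq0}N(m)\sum_hW_0\Big(\frac{m^2h}A\Big)\Big|\sum_jx_j\theta(m^2h)^j\sum_{c\neq0}G_\sigma(h,c)\omega_j(mc)W\Big(\frac{mc}C\Big)\Big|^2.
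\]
This equals $\sum_{j_1,j_2}x_{j_1}\overline{x_{j_2}}\,\mathcal{R}(\Psi_{j_1,j_2})$, where $\Psi_{j_1,j_2}$ is as in Lemma \ref{RSbound}, with characters $\omega_{j_1}$, $\omega_{j_2}$ and $\eta=\theta^{j_1-j_2}$. We use part (i) of that lemma if $|j_1-j_2|\leq X^\eps$, and part (iii) otherwise. The total is
\[
\ll X^\eps C^2\Big(A^2+AT^2+\sum_{1\leq u\leq V}\Big(\frac{A^2}u+u^2T^2\Big)\Big),
\]
which proves the proposition.
\end{proof}

\section{Average Type-I estimates}
We now combine Theorem \ref{hybrid} with the functional equation.

\begin{prop}\label{secondmoment}
Let $A\geq1$ and $1\leq T\leq X$, and let $\Omega$ be a progression with $\|\omega\|\ll T$ for all $\omega\in\Omega$. Then
\[
\sum_{\omega\in\Omega}\ \sumstar_{N(a)\leq A}|P_\beta(a^2,\omega;B)|^2\ll X^\eps B\big(AT^3+(AB)^{1/2}\big).
\]
\end{prop}

\begin{proof}
Put $Y=AT^3$, and let $\|\cdot\|_2$ be the $\ell^2$ norm in the pair $(a,\omega)$. We first show that
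\begin{equation}\label{Zmoment}
\|Z_\beta(s_0,a^2,\omega)\|_2\ll Y^{1/2+O(\eps)},\qquad s_0:=1/2+\eps.
\end{equation}
This part of the argument needs no upper bound on $T$.

For any $L=1,2,4,\dots$, let $Z^L_\beta$ be the part of the double series \eqref{Zdef} with $L/2<N(ce^4)\leq L$. Apply Lemma \ref{local}(i) to $Z^L_{\beta}(s,\nu a^2,\omega^{\pm1})$, and fix $d$ and $e$. The progression has length $O(T)$. By Theorem \ref{hybrid}, with outer variable $a/d$, these terms have norm
\[
\ll(LY)^\eps N(de)L^{-\Re s}\Big(\frac L{N(d^3e^4)}\Big)^{1/2}\Big(\frac{L+AT^2}{N(d)}\Big)^{1/2}.
\]
Summing over $N(d^3e^4)\leq L$ gives
\begin{equation}\label{block}
\|Z^L_{\beta}(s,\nu a^2,\omega^{\pm1})\|_2\ll(LY)^\eps L^{1/2-\Re s}(L+Y)^{1/2},
\end{equation}
uniformly for bounded $\Re s$.

For $\omega=\omega_{t,\ell}$ put $w_0=3/4-it-s_0$ and $k(w)=w^{-1}(1-w/w_0)\exp(w^2)$. Since $|w_0|\gg1$, the function $k$ decays rapidly on vertical lines, uniformly in $\omega$. Its zero cancels the possible pole of $Z_\beta$. Writing $s=s_0+w$, we have
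\[
Z_\beta(s_0,a^2,\omega)=\frac1{2\pi i}\Big(\int_{\Re s=5/4}-\int_{\Re s=-1/4}\Big)Z_\beta(s,a^2,\omega)Y^wk(w)\,dw.
\]
In the second integral apply the functional equation of Proposition \ref{funceq}. Then split both absolutely convergent series into the parts $Z^L$. For $L\leq Y$ move the two contours to $\Re s=1/2+2\eps$ and $\Re s=1/2-\eps$ respectively. No poles are crossed. For $L>Y$ leave the contours in place. By \eqref{block} and Minkowski's inequality, each part on a line $\Re s=\sigma$ has norm
\[
\ll(LY)^\eps(Y/L)^{|\sigma-1/2|}(L+Y)^{1/2}.
\]
Summing over $L$ proves \eqref{Zmoment}.

Let $\widetilde W$ be the Mellin transform of $W$. Then
\[
P_\beta(a^2,\omega;B)=\frac1{2\pi i}\int_{\Re s=2}\widetilde W(s)B^s\frac{Z_\beta(s,a^2,\omega)}{\zeta(4s-1,\omega^4)}\,ds.
\]
Move the contour to $\Re s=s_0$, where $1/\zeta(4s-1,\omega^4)\ll1$. At $s=s_0+iy$, apply \eqref{Zmoment} to the progression $\omega_{y,0}\Omega$, with $T+|y|$ in place of $T$. This shows that the integral has norm $\ll X^\eps(BY)^{1/2}$. The residue at the possible pole is $\ll B^{3/4}N(a)^{-1/4}(1+\|\omega\|)^{-1}$, and so has norm $\ll B^{3/4}A^{1/4}$.
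\end{proof}

\begin{corollary}\label{type1}
Let $1\leq T\leq X$, let $\Omega$ be a progression of length $U$ with $\|\omega\|\ll T$ for all $\omega\in\Omega$, and let $S$ be as in \eqref{Sdef} and \eqref{ranges}. Then
\begin{equation}\label{type1a}
\sum_{\omega\in\Omega}|S(\omega)|^2\ll X^{1+\eps}(AT^3+X^{1/2}).
\end{equation}
If moreover $T\geq X^{1/9}$ and $\|\omega\|\asymp T$ on $\Omega$, then for $1\leq V\leq U$,
\begin{equation}\label{type1b}
\frac1U\sum_{\omega\in\Omega}|S(\omega)|^2\ll X^{1+\eps}\min\Big\{A^2+T^2,\ \frac{A^2+AT^2}V+T^2V^2\Big\}.
\end{equation}
\end{corollary}

\begin{proof}
Suppose that, for both classes $\beta$, all $B'\leq B$ and all sequences $y_a$, we have
\begin{equation}\label{opnorm}
\sum_{\omega\in\Omega}\Big|\sumstar_{N(a)\leq A}y_a\omega(a)P_\beta(a^2,\omega;B')\Big|^2\ll X^\eps B'\mathcal{M}\sum_a|y_a|^2.
\end{equation}
Insert Lemma \ref{local}(ii) into \eqref{Sdef}. Only $N(d^3e^4)\ll B$ contribute. For fixed $d,e$, the sum over $a/d$ is of the type in \eqref{opnorm}, with $O(A/N(d))$ bounded coefficients. By Minkowski's inequality,
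\[
\Big(\sum_{\omega\in\Omega}|S(\omega)|^2\Big)^{1/2}\ll X^\eps\sum_{N(d^3e^4)\ll B}N(de)\Big(\frac{B\mathcal{M}}{N(d^3e^4)}\cdot\frac A{N(d)}\Big)^{1/2}\ll X^\eps(X\mathcal{M})^{1/2}.
\]
The Cauchy--Schwarz inequality and Proposition \ref{secondmoment} give \eqref{opnorm} with $\mathcal{M}=AT^3+X^{1/2}$. Under the additional hypotheses, Proposition \ref{parseval} and \eqref{FtoP} likewise give $\mathcal{M}=U(A^2+T^2)$. Finally, cut $\Omega$ into $O(U/V)$ progressions of length at most $V$. Then Proposition \ref{spectral} gives $\mathcal{M}=UV^{-1}(A^2+AT^2+T^2V^3)$.
\end{proof}

\section{Proofs of Theorems \ref{mainthm} and \ref{meanthm}}
We first collect the estimates for $H(\omega)$.

\begin{prop}\label{Hprop}
Let $1\leq T\leq X$.
\begin{enumerate}
\item[(i)] If $\Omega$ is a progression on which $\|\omega\|\ll T$, then $\sum_{\omega\in\Omega}|H(\omega)|^2\ll X^{3/2+\eps}T^{3/2}$.
\item[(ii)] If $\|\omega\|\ll T$, then $H(\omega)\ll X^\eps\big(\min\{X^{3/4}T^{3/4},X^{5/6}\}+X^{1/2}T\big)$.
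\item[(iii)] If $\Omega$ is a progression of length $T\leq X^{1/4}$ on which $\|\omega\|\asymp T$, then
\[
\frac1T\sum_{\omega\in\Omega}|H(\omega)|^2\ll X^{14/9+\eps}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{reduce} it suffices to prove these bounds for $S$, since passing to $\Omega'$ changes $\|\omega\|$ by at most $1$. Let $U\ll T$ be the length of $\Omega$. Part (i) follows from Proposition \ref{type2} and \eqref{type1a}, because
\[
\min\{B,AT^3\}\leq(ABT^3)^{1/2}\ll X^{1/2}T^{3/2}.
\]

The bound in (ii) increases with $T$, so we may assume $T\asymp1+\|\omega\|$. For $T\leq X^{1/9}$ use (i). For larger $T$ take $U=1$, and use Proposition \ref{type2} if $A\geq X^{1/3}$ and \eqref{type1b} otherwise. This gives $|S(\omega)|^2\ll X^{1+\eps}(X^{2/3}+T^2)$, as required.

Part (iii) follows from (i) if $T\leq X^{1/9}$, so let $T>X^{1/9}$. If $A\geq X^{4/9}/T$, then $B/T\ll X^{5/9}$, and Proposition \ref{type2} suffices. Suppose that $A<X^{4/9}/T$. If $T\geq X^{1/6}$, then $A^2+T^2\ll X^{5/9}$. If $T<X^{1/6}$, take $V=X^{1/9}$. Then
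\[
\frac{A^2}V\leq X^{5/9},\qquad\frac{AT^2}V\leq X^{1/3}T\leq X^{1/2},\qquad T^2V^2\leq X^{5/9}.
\]
In both cases \eqref{type1b} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We may assume $|\ell|\leq X^{1/2}$, since otherwise the bound is trivial. It suffices to treat the region $X/2<N(c)\leq X$, $\arg c\in I$. In the coordinates $(\log N(c),\arg c)$, convolve its indicator function with a smooth bump function of width $X^{-2/9}$ in each variable. This affects only the lattice points within $O(X^{5/18})$ of a boundary of length $O(X^{1/2})$, and there are $O(X^{7/9})$ of these. Insert the factor $R(N(c)/X)$, which equals $1$ on the support, and apply Fourier inversion. Frequencies beyond $X^{1/4}$ are negligible. So the sum is
\[
\ll X^{7/9+\eps}+\sum_{|k|\leq X^{1/4}}\int_{|t|\leq X^{1/4}}\frac{|H(\omega_{t,\ell+k})|}{(1+|t|)(1+|k|)}\,dt.
\]

Where $\max\{|t|,|k|\}\leq4(1+|\ell|)$, Proposition \ref{Hprop}(ii) gives an acceptable contribution. Divide the rest into ranges $T<\max\{|t|,|k|\}\leq2T$, where $T=2^j(1+|\ell|)\leq X^{1/4}$ and $j\geq2$. In such a range $\|\omega_{t,\ell+k}\|\asymp T$. If $|k|>T$, fix $t$ and let $k$ vary. If $|t|>T$, fix $k$ and the fractional part of $t$, and let the integer part of $t$ vary. In either case the characters run through two progressions of length $T$, and the varying coordinate carries a weight $O(1/T)$. By the Cauchy--Schwarz inequality and Proposition \ref{Hprop}(iii), they contribute $O(X^{7/9+\eps})$. The remaining coordinate and the sum over $T$ cost only logarithms.
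\end{proof}

\begin{proof}[Proof of Theorem \ref{meanthm}]
We may assume $|\ell|\leq X^{1/3}$. Put $\Delta(x)=\Sigma_\beta(x,\ell)-\Sigma_\beta(x/2,\ell)$. Since $\Sigma_\beta(x,\ell)=\sum_{j\geq0}\Delta(2^{-j}x)$, Minkowski's inequality reduces the theorem to the same bound for $\Delta$. Smooth the cutoff in $\log N(c)$ at width $X^{-1/4}$. For $X\leq x\leq2X$ this gives
\[
\Delta(x)=\int_{|t|\leq X^{1/3}}f(t)H(\omega_{t,\ell})x^{it}\,dt+O(X^{3/4+\eps}),
\]
where $f(t)\ll(1+|t|)^{-1}$ does not depend on $x$. Consider a dyadic range $1+|t|\asymp T$. Integrating Proposition \ref{Hprop}(i) over the fractional part of $t$, we get
\[
\int_{1+|t|\asymp T}|H(\omega_{t,\ell})|^2\,dt\ll X^{3/2+\eps}(T+|\ell|)^{3/2}.
\]
By the Hausdorff--Young and H\"older inequalities, the contribution of this range has $L^4(dx/x)$ norm
\[
\ll\frac1T\Big(\int_{1+|t|\asymp T}|H(\omega_{t,\ell})|^{4/3}dt\Big)^{3/4}
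\ll X^{3/4+\eps}\Big(\frac{T+|\ell|}T\Big)^{3/4}.
\]
Summing over the $O(\log X)$ values of $T\geq1$ completes the proof.
\end{proof}

\begin{thebibliography}{DDFW26}

\bibitem[DDFW26]{DDFW}
C.~David, L.~Devin, A.~Fazzari and E.~Waxman, \emph{Average analytic rank for the $L$-functions of the elliptic curves $y^2=x^3-dx$}, arXiv:2608.06286.

\bibitem[DDHL23]{DDHL}
C.~David, A.~Dunn, A.~Hamieh and H.~Lin, \emph{Quartic Gauss sums over primes and metaplectic theta functions}, arXiv:2306.11875. Numbering refers to the version with the corrected Conjecture 1.2.

\bibitem[dFDH26]{dFDH}
A.~de~Faveri, A.~Dunn and J.~Hoffstein, \emph{Non-orthogonality of the cubic and quartic large sieves via Rankin--Selberg}, arXiv:2607.07911.

\bibitem[Dia04]{Dia}
A.~Diaconu, \emph{Mean square values of Hecke $L$-series formed with $r$-th order characters}, Invent. Math. \textbf{157} (2004), 635--684.

\bibitem[DR24]{DR}
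A.~Dunn and M.~Radziwi\l\l, \emph{Bias in cubic Gauss sums: Patterson's conjecture}, Ann. of Math. (2) \textbf{200} (2024), 967--1057.

\bibitem[GL13]{GL}
L.~Goldmakher and B.~Louvel, \emph{A quadratic large sieve inequality over number fields}, Math. Proc. Cambridge Philos. Soc. \textbf{154} (2013), 193--212.

\bibitem[HB95]{HB95}
D.~R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem[HB00]{HB00}
D.~R. Heath-Brown, \emph{Kummer's conjecture for cubic Gauss sums}, Israel J. Math. \textbf{120} (2000), 97--124.

\bibitem[HBP79]{HBP}
D.~R. Heath-Brown and S.~J. Patterson, \emph{The distribution of Kummer sums at prime arguments}, J. Reine Angew. Math. \textbf{310} (1979), 111--130.

\bibitem[Iwa02]{Iwa}
H.~Iwaniec, \emph{Spectral methods of automorphic forms}, second ed., Graduate Studies in Mathematics, vol.~53, Amer. Math. Soc., 2002.

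\bibitem[Ji26]{Ji}
X.~Ji, \emph{Proof of the Quasi Riemann Hypothesis using $\mathbb{Q}(i)$}, arXiv:2611.16665.

\bibitem[Jut75]{Jut}
M.~Jutila, \emph{On mean values of Dirichlet polynomials with real characters}, Acta Arith. \textbf{27} (1975), 191--198.

\bibitem[Kub69]{Kub}
T.~Kubota, \emph{On automorphic functions and the reciprocity law in a number field}, Kinokuniya, Tokyo, 1969.

\bibitem[Luo95]{Luo}
W.~Luo, \emph{The spectral mean value for linear forms in twisted coefficients of cusp forms}, Acta Arith. \textbf{70} (1995), 377--391.

\bibitem[Mon71]{Mon}
H.~L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math., vol.~227, Springer, 1971.

\bibitem[Ono09]{On}
K.~Onodera, \emph{Bound for the sum involving the Jacobi symbol in $\mathbb{Z}[i]$}, Funct. Approx. Comment. Math. \textbf{41} (2009), 71--103.

\bibitem[Ope26a]{OAIa}
OpenAI, \emph{An unconditional first moment for cubic Gauss sums}, preprint (2026), github.com/openai/math.

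\bibitem[Ope26b]{OAIb}
OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (2026), github.com/openai/math.

\bibitem[Pat78]{Pat78}
S.~J. Patterson, \emph{On the distribution of Kummer sums}, J. Reine Angew. Math. \textbf{303/304} (1978), 126--143.

\bibitem[Pat87]{Pat87}
S.~J. Patterson, \emph{The distribution of general Gauss sums and similar arithmetic functions at prime arguments}, Proc. London Math. Soc. (3) \textbf{54} (1987), 193--215.

\bibitem[Qi24]{Qi}
Z.~Qi, \emph{On the twisted spectral large sieve inequality for $\mathrm{PGL}_2(\mathbb{Z}[i])\backslash\mathrm{PGL}_2(\mathbb{C})$}, arXiv:2407.17711.

\bibitem[Suz83]{Suz}
T.~Suzuki, \emph{Some results on the coefficients of the biquadratic theta series}, J. Reine Angew. Math. \textbf{340} (1983), 70--117.

\bibitem[Ven10]{Ven}
A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. (2) \textbf{172} (2010), 989--1094.

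\end{thebibliography}
\end{document}
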